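\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Aff}{{\mathbb{A}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\CO}{{\mathcal{O}}}
\newcommand{\CF}{{\mathcal{F}}}
\newcommand{\CM}{{\mathcal{M}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\bK}{{\overline{K}}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
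\newtheorem{remark}[theorem]{Remark}

\title{On Fano varieties with finitely many rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study hypersurfaces in the quotient of a projective space of characteristic $p$ by the vector field
$\sum y_i^2\,\partial/\partial y_i$. Among them we find, over every infinite finitely generated field $K$
of characteristic $p$ and in every dimension $n \ge 3p-2$, smooth Fano varieties whose set of $K$-points
is finite and nonempty. In large dimension the number of points can be prescribed. Thus a smooth Fano
variety with a rational point need not be unirational, and over a global function field its rational points
need not be Zariski dense.
\end{abstract}

\maketitle

\section{Introduction}

A Fano variety over a field $K$ is a smooth projective geometrically connected variety $Y$ with ample
anticanonical class. Over the algebraic closure such a variety is covered by rational curves, and one expects
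a single $K$-point to force the existence of many rational curves and points over $K$ itself.
The following result of J.~Koll\'ar is among the strongest evidence for this.

\begin{theorem}[\cite{Ko99}]\label{kollar}
Let $Y$ be a smooth projective separably rationally connected variety over a local field $L$.
Then every point of $Y(L)$ is the image of $0$ under a morphism $f:\PP^1_L \to Y$ with $f^*T_Y$ ample.
\end{theorem}

Over other fields there is a long-standing question. Let $Y$ be a Fano variety of positive dimension over an
infinite field $K$, and assume $Y(K) \ne \emptyset$.
\begin{equation}\label{question}
\text{\em Is $Y$ unirational over $K$? Is $Y(K)$ at least Zariski dense?}
\end{equation}
Both answers are positive for cubic hypersurfaces over any field~\cite{Ko02}. For a global field,
density is the premise of Manin's conjecture on points of bounded height; see~\cite{FMT} for number fields
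and~\cite{Pe,LT} for function fields. We know of no earlier counterexample to either part of~\eqref{question},
over any field.

We show that both answers are negative in every positive characteristic.
Let $K$ be an infinite finitely generated field of characteristic $p$, for instance $K = \FF_p(t)$.
Our main result, Theorem~\ref{main}, provides in every dimension $n \ge 3p-2$ a Fano variety $Y$ over $K$,
of geometric Picard number one, with
$$
0 < \#Y(K) < \infty.
$$
So there are examples among fourfolds over $\FF_2(t)$. If $n$ is large, $Y(K)$ can be made to consist of a single
point. Moreover, $Y$ receives no nonconstant morphism from $\PP^1$, even over a suitable completion of $K$.

Our varieties are hypersurfaces in the quotient $Z$ of a projective space by the vector field
$$
\partial = \sum y_i^2\frac{\partial}{\partial y_i}.
$$
The singularities of $Z$ are isolated, so a general hypersurface $Y \subset Z$ misses them.
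Taking the quotient lowers the anticanonical degree by $p-1$, whatever the dimension, so $Y$ is often Fano.
The preimage of $Y$ is an ordinary hypersurface $X$, and $X \to Y$ is purely inseparable of degree $p$.
A descent argument shows that {\em all but finitely many $K$-points of $Y$ lift to $X$}.
It then remains to choose the equation so that $Y$ has a point and $X$ has none.

The closest earlier work is that of J.~Waldron and J.~Witaszek~\cite{WW}, who found an irregular smooth Fano fourfold
in positive characteristic. By~\cite{Go} a variety with $H^1(\CO) \ne 0$ is not separably rationally connected.
We claim no novelty for this geometric phenomenon, and we have not determined whether our fourfolds are forms of
theirs. Singular Fano varieties without free rational curves are discussed in~\cite{LT}.
Several ideas used below are classical. Cutting away the singularities of a quotient is the method of Godeaux and
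Serre~\cite{Se}. Quotients of projective space by the vector field $\sum y_i^p\,\partial/\partial y_i$,
which equals $\partial$ for $p=2$, were used by M.~Hirokado~\cite{Hi}. Finiteness of rational points
caused by inseparability was observed by J.~Oesterl\'e~\cite{Oe} for wound unipotent groups
and by J.~F.~Voloch~\cite{Vo} for curves that change genus. The anisotropic forms of Section~\ref{ss-def} are those of
S.~Lang~\cite{La}.

The method needs an imperfect ground field. It says nothing about~\eqref{question} in characteristic zero,
nor about unirationality over an algebraically closed field.

Section~\ref{s-pre} collects the facts we need on vector fields, Selmer groups and anisotropic forms.
Section~\ref{s-quot} describes the quotient $Z$ and its rational points.
In Section~\ref{s-hyp} we pass to hypersurfaces in $Z$ and formulate the main theorem,
which is proved in Section~\ref{s-proof}.

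\section{Preliminaries}\label{s-pre}

All fields have characteristic $p > 0$. For a field $L$ we write $\Omega_L$ for the space of K\"ahler differentials of $L$
over $\FF_p$. The kernel of $d:L \to \Omega_L$ is $L^p$, so $\dlog f = df/f$ defines an injective homomorphism
$$
\dlog: L^\times/L^{\times p} \to \Omega_L.
$$

Throughout, $K$ is an infinite field finitely generated over $\FF_p$, and $\bK$ is its algebraic closure.
We fix the discrete valuation $v$ of $K$ given by a prime divisor on a normal model of $K$, and an element
$t \in K$ with $v(t) = 1$. The completion is denoted by $K_v$. The residue field $\kappa$ of $v$ is finitely generated over
$\FF_p$. Extending its field of constants, we see that $\kappa$ has an extension of every finite degree.

\subsection{Quotients by vector fields}

Let $V$ be a smooth variety over a perfect field and $\CF \subset T_V$ a line subbundle closed under $p$-th powers.
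The {\sf quotient} $V/\CF$ has the same topological space as $V$, and its structure sheaf consists of the functions killed
by $\CF$.

\begin{lemma}[\cite{RS,Ek}]\label{canform}
The variety $V/\CF$ is smooth, and the projection $\pi:V \to V/\CF$ satisfies
$$
\pi^*\omega_{V/\CF} \cong \omega_V \otimes \CF^{\otimes(1-p)}.
$$
\end{lemma}

\subsection{Selmer groups}

By a {\sf model ring} we mean a normal finitely generated $\FF_p$-subalgebra $A \subset K$ with fraction field $K$.
Every finite subset of $K$ lies in a model ring.

\begin{definition}
The {\sf Selmer group} $\Sel(A) \subset K^\times/K^{\times p}$ consists of the classes whose order at every prime
of height one of $A$ is divisible by $p$.
\end{definition}

The following fact is well known.

\begin{lemma}\label{selfin}
The group $\Sel(A)$ is finite.
\end{lemma}
\begin{proof}
Let $V$ be a normal projective compactification of $\Spec A$, and $B$ the sum of the prime divisors on $V$ which do not meet
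$\Spec A$. Let $x$ be a uniformizer at a prime divisor of $V$, and write $f = x^kg$ with $g$ a unit there. Then
$\dlog f = k\,dx/x + dg/g$. Hence for $f \in \Sel(A)$ the form $\dlog f$ has at most simple poles along $B$
and no other poles in codimension one. Such forms are the global sections of a coherent reflexive sheaf on $V$,
so they make up a finite-dimensional vector space over $\FF_p$. Since $\dlog$ is injective, we are done.
\end{proof}

\subsection{Definite forms}\label{ss-def}

For a vector $z = (z_i)$ with entries in $K_v$ put $v(z) = \min_i v(z_i)$.

\begin{definition}
A homogeneous polynomial $F$ of degree $d$ with coefficients in $K$ is {\sf definite} if there is a constant $C$ such that
$v(F(z)) \le d\,v(z) + C$ for every nonzero vector $z$ with entries in $K_v$.
\end{definition}

A definite form has no nontrivial zeros over $K_v$. Definiteness is preserved by products and by invertible linear
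substitutions. If $F$ is definite and all coefficients of a form $G$ of the same degree have valuation greater than $C$,
then $F+G$ is definite as well.

\begin{lemma}[cf.~\cite{La}]\label{lang}
For every $e \ge 1$ there is a definite form $\Psi_e$ of degree $e$ in $e^2$ variables.
\end{lemma}
\begin{proof}
Take the norm form of an extension of $\kappa$ of degree $e$ and lift its coefficients to the valuation ring of $v$ in $K$.
This gives a form $\Nm$ of degree $e$ in $e$ variables with $v(\Nm(z)) = e\,v(z)$. Divide $e^2$ variables into
groups $z^{(0)},\dots,z^{(e-1)}$ of size $e$ and put $\Psi_e = \sum_j t^j\Nm(z^{(j)})$.
The nonzero summands have valuations distinct modulo $e$, hence $v(\Psi_e(z)) \le e\,v(z) + e - 1$.
\end{proof}

\section{A quotient of the projective space}\label{s-quot}

Here we construct the ambient variety of our examples and describe its points over an arbitrary field.

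\subsection{Local structure}

Fix $N \ge 3$. Consider the derivation $\partial = \sum y_i^2\,\partial/\partial y_i$ of the ring $\FF_p[y_0,\dots,y_{N-1}]$.
It raises the degree by one, so $R = \Ker\partial$ is a graded subring. It contains the elements $u_i = y_i^p$.
Thus we have finite morphisms
$$
\PP = \Proj\FF_p[y] \xrightarrow{\ \pi\ } Z = \Proj R \xrightarrow{\ \rho\ } \PP' = \Proj\FF_p[u].
$$
Both are universal homeomorphisms, hence injective on points with values in any field.
The structure sheaf of $Z$ is the kernel of $\partial:\CO_\PP \to \CO_\PP(1)$.
Put $\CM = \rho^*\CO_{\PP'}(1)$. Then $\pi^*\CM = \CO_\PP(p)$, and the elements of $R_{pD}$ are sections of $\CM^{D}$.

Let $\Sigma \subset \PP$ be the finite set of points represented by nonzero vectors with entries in $\{0,1\}$.
It is the set of common zeros of the cubics $y_iy_j(y_j-y_i)$. We use the same letter for its images in $Z$ and $\PP'$,
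and put
$$
U = Z \setminus \Sigma.
$$

Let $P$ be a geometric point of $\PP\setminus\Sigma$. Choose indices $a,b$ such that $y_ay_b(y_b-y_a)$ does not vanish at $P$.
Define rational functions
\begin{equation}\label{coord}
w_i = 1 - \frac{y_a}{y_i} \quad (i \ne a),
\qquad
w = w_b,
\qquad
c_i = \begin{cases} w_i/w, & \text{if $y_i(P) \ne 0$} \\ w/w_i, & \text{if $y_i(P) = 0$} \end{cases}
\quad (i \ne a,b),
\end{equation}
and put $s = w^p$. We write $w(u)$ and $c_i(u)$ for the same expressions in the variables $u$.

\begin{lemma}\label{chart}
The functions $(w,c_i)$ give an open embedding of a neighborhood of $P$ into $\Gm\times\Aff^{N-2}$, and in these coordinates
$\partial = y_aw\,\partial/\partial w$. The functions $(s,c_i)$ give an open embedding of a neighborhood of $\pi(P)$ in $Z$
into $\Gm\times\Aff^{N-2}$. Finally,
\begin{equation}\label{rho}
w(u) = s,\qquad c_i(u) = c_i^p.
\end{equation}
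\end{lemma}
\begin{proof}
The functions $y_i/y_a$ embed the chart $y_a \ne 0$ as an open subset of $(\PP^1)^{N-1}$, and $w_i$ is a fractional linear
coordinate on the $i$-th factor. The function $w$ is invertible at $P$. If $y_i(P) \ne 0$ then $w_i$ is regular at $P$,
and otherwise $w_i^{-1} = y_i/(y_i-y_a)$ is. This gives the first embedding. Next,
$$
\partial w_i = -\frac{y_a^2y_i - y_ay_i^2}{y_i^2} = y_aw_i,
$$
so $\partial w = y_aw$ and $\partial c_i = 0$. Hence near $P$ the sheaf $\CO_Z$ is the kernel of $\partial/\partial w$,
that is, $\pi$ is the map $(w,c_i) \mapsto (w^p,c_i)$. The equalities~\eqref{rho} hold because the expressions~\eqref{coord}
have coefficients in $\FF_p$.
\end{proof}

\begin{corollary}\label{canu}
The variety $U$ is smooth, and $\pi^*\omega_U \cong \CO(p-1-N)$ on $\PP\setminus\Sigma$.
\end{corollary}
\begin{proof}
By Lemma~\ref{chart} the section $\partial$ of $T_\PP(1)$ has no zeros on $\PP\setminus\Sigma$.
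So it defines there a line subbundle $\CF \cong \CO(-1)$ of the tangent bundle. Locally $\CF$ is generated by
$\partial/\partial w$, hence it is closed under $p$-th powers. The quotient is $U$, and Lemma~\ref{canform} applies.
\end{proof}

We say that a space of sections of $\CM^D$ over $K$ {\sf generates $1$-jets} at a point $Q \in U(\bK)$
if, after extension of scalars to $\bK$, it surjects onto $\CM^D\otimes\CO/\fm_Q^2$.

\begin{corollary}\label{jets}
For $D \ge 2$ the space $R_{pD}\otimes K$ generates $1$-jets at every point of $U(\bK)$.
\end{corollary}
\begin{proof}
Write $Q = \pi(P)$ and use the coordinates~\eqref{coord}. Multiplying by $u_b^{D-2}$ we reduce to $D = 2$.
Each $c_i$ is a ratio $A_i/B_i$ of quadratic forms in $y$ with $B_i(P) \ne 0$. The polynomial $c_iB_i^p = A_iB_i^{p-1}$
is killed by $\partial$, so it lies in $R_{2p}$. So do $B_i^p$, $u_b^2$ and $su_b^2 = u_b(u_b-u_a)$.
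By Lemma~\ref{chart} the sections
$$
u_b^2,\qquad (s - s(Q))u_b^2,\qquad (c_i - c_i(Q))B_i^p
$$
span the space of $1$-jets at $Q$.
\end{proof}

\subsection{Rational points}

Let $L$ be any field and $Q \in U(L)$. Write $\rho(Q) = (u_0:\ldots:u_{N-1})$ with $u_i \in L$.
Since $Q \notin \Sigma$, the coordinates $u_i$ take at least two distinct nonzero values.
So for each $i$ we can choose $j$ with $u_j \ne 0$ and $u_j \ne u_i$, and put
\begin{equation}\label{fi}
f_i(Q) = 1 - \frac{u_i}{u_j} \in L^\times/L^{\times p}.
\end{equation}

\begin{lemma}\label{good}
$(i)$ The class $f_i(Q)$ does not depend on $j$.

$(ii)$ Let $\nu$ be a discrete valuation of $L$ such that the reduction of $\rho(Q)$ at $\nu$ does not lie in $\Sigma$.
Then $\nu(f_i(Q))$ is divisible by $p$ for all $i$.
\end{lemma}
\begin{proof}
$(i)$ If $u_i = 0$ then $f_i(Q) = 1$ for any $j$. Otherwise let $j,k$ be two choices, and use the coordinates~\eqref{coord}
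with $a = i$, $b = j$. By~\eqref{rho} the ratio of $1 - u_i/u_k$ and $1 - u_i/u_j$ equals $c_k(Q)^p$, and $c_k(Q) \in L$.

$(ii)$ Scale the $u_i$ so that $\min\nu(u_i) = 0$. Their residues take at least two distinct nonzero values.
So for each $i$ there is $j$ such that $u_j$ and $u_j-u_i$ are both units. For this $j$ the element~\eqref{fi} is a unit.
\end{proof}

The next statement is the heart of the paper.

\begin{proposition}\label{dich}
Let $Q \in U(L)$.

$(i)$ If all the classes $f_i(Q)$ are trivial, then $Q \in \pi(\PP(L))$.

$(ii)$ Otherwise there is a nonzero $\alpha \in \Omega_L$ such that
\begin{equation}\label{alpha}
\dlog f_i(Q) = u_i\,\alpha \qquad\text{for all $i$.}
\end{equation}
In particular, in this case $Q$ is determined by the classes $f_0(Q),\dots,f_{N-1}(Q)$.
\end{proposition}
\begin{proof}
Suppose that $u_i$ and $u_j$ are nonzero and distinct. Then we may compute $f_i(Q)$ using $j$, and $f_j(Q)$ using $i$.
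This gives
$$
\frac{f_i(Q)}{f_j(Q)} = -\frac{u_i}{u_j},
\qquad
\frac{\dlog f_i(Q)}{u_i} = \frac{u_i\,du_j - u_j\,du_i}{u_iu_j(u_j-u_i)} = \frac{\dlog f_j(Q)}{u_j}.
$$
In case $(i)$ the first equality shows that all ratios of nonzero coordinates are $p$-th powers (note that $-1 = (-1)^p$).
So $\rho(Q) = \rho(\pi(P))$ for some $P \in \PP(L)$, and $Q = \pi(P)$ by injectivity of $\rho$.

The second equality shows that the form $u_i^{-1}\dlog f_i(Q)$ is the same for all $i$ with $u_i \ne 0$.
Indeed, two indices with equal coordinates can both be compared with a third one. Call this form $\alpha$.
Then~\eqref{alpha} holds for all $i$, both sides being zero if $u_i = 0$. In case $(ii)$ we have $\alpha \ne 0$
since $\dlog$ is injective. So the forms $\dlog f_i(Q)$ span a line in $\Omega_L$, and their ratios are the ratios of
the coordinates of $\rho(Q)$.
\end{proof}

\begin{corollary}\label{xi}
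For every model ring $A \subset K$ the set
$$
\Xi(A) = \{ Q \in U(K) \setminus \pi(\PP(K)) \mid f_i(Q) \in \Sel(A) \text{ for all $i$} \}
$$
is finite.
\end{corollary}
\begin{proof}
By Proposition~\ref{dich} it injects into $\Sel(A)^N$, which is finite by Lemma~\ref{selfin}.
\end{proof}

\section{Fano hypersurfaces in the quotient}\label{s-hyp}

We now apply the above to hypersurfaces in $Z$ and formulate the main theorem.

Let $D \ge 2$, and let $F \in R_{pD}\otimes K$ be a form which vanishes at no point of $\Sigma$.
Every definite form in $R_{pD}\otimes K$ has this property, since the points of $\Sigma$ are defined over $\FF_p$.
As a section of $\CM^D$, the form $F$ defines a projective scheme $Y_F \subset U_K$.
As a polynomial in $y$, it defines a hypersurface $X_F = \pi^{-1}(Y_F) \subset \PP_K$ of degree $pD$.

\begin{proposition}\label{fano}
If $Y_F$ is smooth and $N \ge p(D+1)$, then $Y_F$ is a Fano variety of dimension $N-2$ and of geometric Picard number one.
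\end{proposition}
\begin{proof}
The morphism $\pi:X_F \to Y_F$ is finite and surjective, so $Y_F$ is geometrically connected of dimension $N-2$.
By adjunction and Corollary~\ref{canu},
$$
\pi^*\omega_{Y_F}^{-1} \cong \CO_{X_F}(N - p + 1 - pD).
$$
This bundle is ample, hence so is $\omega_{Y_F}^{-1}$. Since $N \ge 6$, the hypersurface $X_F$ has dimension at least $4$,
and its geometric Picard group is $\ZZ$ by the Grothendieck--Lefschetz theorem for complete
intersections~\cite[Expos\'e~XII]{SGA2}, which does not require smoothness. It remains to note that $\pi^*$ is injective
on numerical classes of line bundles.
\end{proof}

Below, $F(\sigma)$ denotes the value of $F$ on the vector with entries in $\{0,1\}$ representing $\sigma \in \Sigma$.

\begin{proposition}\label{finite}
Let $A$ be a model ring containing the coefficients of $F$ and the elements $F(\sigma)^{-1}$, $\sigma \in \Sigma$. Then
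$$
Y_F(K) \setminus \pi(X_F(K)) \subset \Xi(A).
$$
In particular, if $X_F(K)$ is empty then $Y_F(K)$ is finite.
\end{proposition}
\begin{proof}
We have $F(y)^p = F'(u)$, where $F'$ is obtained from $F$ by raising the coefficients to the $p$-th power.
Let $Q \in Y_F(K)$ and let $\fp \subset A$ be a prime of height one. The form $F'$ vanishes at $\rho(Q)$,
so its reduction modulo $\fp$ vanishes at the reduction of $\rho(Q)$. But $F'(\sigma) = F(\sigma)^p$ is a unit of $A$
for each $\sigma \in \Sigma$. Hence the reduction of $\rho(Q)$ is not in $\Sigma$, and Lemma~\ref{good} gives
$f_i(Q) \in \Sel(A)$. Finally, if $Q = \pi(P)$ with $P \in \PP(K)$, then $P \in X_F(K)$.
\end{proof}

The same argument controls rational curves.

\begin{proposition}\label{nocurves}
Let $L \supset K$ be a field with $X_F(L) = \emptyset$. Then every $L$-morphism $\varphi:\PP^1_L \to (Y_F)_L$ is constant.
\end{proposition}
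\begin{proof}
Let $Q \in U(L(z))$ be the restriction of $\varphi$ to the generic point of $\PP^1_L$.
Since $X_F$ is projective and has no $L$-points, it has no $L(z)$-points either.
So we are in case $(ii)$ of Proposition~\ref{dich}.

The image of $\varphi$ misses $\Sigma$. By Lemma~\ref{good} the divisor of each $f_i(Q)$ on $\PP^1_L$ is divisible by $p$,
so $f_i(Q)$ is represented by a constant $g_i \in L^\times$. The natural map $\Omega_L\otimes_L L(z) \to \Omega_{L(z)}$
is injective. Thus~\eqref{alpha} shows that the vectors $\dlog g_i \in \Omega_L$ span a line, and that the ratios of the
coordinates of $\rho(Q)$ lie in $L$. So $\rho\circ\varphi$ is constant, and so is $\varphi$, because $\rho$ is finite.
\end{proof}

We can now formulate our result.

\begin{theorem}\label{main}
Let $K$ be an infinite finitely generated field of characteristic $p > 0$.

$(i)$ For every $n \ge 3p-2$ there is a Fano variety $Y$ of dimension $n$ over $K$ such that $Y(K)$ is finite and nonempty.

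$(ii)$ For every $m \ge 1$, and every $n$ sufficiently large in terms of $p$ and $m$, there is a Fano variety $Y$ of dimension $n$
over $K$ with exactly $m$ rational points.

In both cases $Y$ has geometric Picard number one, and every morphism $\PP^1_{K_v} \to Y_{K_v}$ over $K_v$ is constant.
In particular, $Y$ is unirational neither over $K$ nor over $K_v$.
\end{theorem}

\begin{remark}
As $Y$ is smooth and has a $K$-point, the set $Y(K_v)$ is Zariski dense. If $K$ is a global field then $K_v$ is local.
So Theorem~\ref{kollar} becomes false if separable rational connectedness is replaced by the Fano property.
\end{remark}

\begin{remark}
The finiteness of $Y(K)$ is not claimed to survive finite extensions of $K$. What survives is Proposition~\ref{finite}:
over each finitely generated extension, all but finitely many points of $Y_F$ come from $X_F$.
\end{remark}

\section{The choice of an equation}\label{s-proof}

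We need a definite form $F$ for which $Y_F$ is smooth and has a rational point.
First we write down a definite form vanishing at some explicit points of $U(K)$, ignoring smoothness.
Then we perturb it slightly in the $v$-adic topology.

\subsection{A definite equation}

For $r \ge 0$ consider the points
$$
P_r = (t^{r+1/p}:-1:0:\ldots:0) \in \PP(\bK)\setminus\Sigma,
\qquad
Q_r = \pi(P_r).
$$
In the coordinates of Lemma~\ref{chart} with $a = 0$, $b = 1$, the point $Q_r$ is given by
\begin{equation}\label{qr}
s = 1 - \frac{u_0}{u_1} = 1 + t^{pr+1},\qquad c_2 = \dots = c_{N-1} = 0.
\end{equation}
So the $Q_r$ are distinct $K$-points of $U$, although the $P_r$ are not defined over $K$.
Put $\Pi_m = \{Q_0,\dots,Q_{m-1}\}$.

\begin{lemma}\label{f0}
Let $m,e \ge 1$ and $N \le pe^2$. Then $R_{pme}\otimes K$ contains a definite form $F_0$ which vanishes on $\Pi_m$.
\end{lemma}
\begin{proof}
Set $y_i = 0$ for $i \ge N$, and put
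$$
\lambda_k = \sum_{j=0}^{p-1} t^jy_{pk+j}^p \quad (0 \le k < e^2),
\qquad
H = \Psi_e(\lambda_0,\dots,\lambda_{e^2-1}),
$$
with $\Psi_e$ as in Lemma~\ref{lang}. Each of the $N$ variables occurs in one of the $\lambda_k$.
For a nonzero $y \in K_v^N$ the nonzero summands of $\lambda_k(y)$ have valuations distinct modulo $p$.
Hence $\min_k v(\lambda_k(y)) \le p\,v(y) + p - 1$. It follows that $H$ is a definite form of degree $pe$. So the form
$$
F_0 = \prod_{r=0}^{m-1} H(y_0,t^ry_1,y_2,\dots,y_{N-1})
$$
is definite too. It is a polynomial in the $y_i^p$, hence lies in $R\otimes K$.
All the $\lambda_k$ vanish at $P_0$, so the $r$-th factor vanishes at $P_r$.
\end{proof}

\subsection{The perturbation}

Let $D \ge 2$, and let $F_0 \in R_{pD}\otimes K$ be a definite form vanishing on $\Pi_m$.

\begin{proposition}\label{perturb}
Let $W \subset R_{pD}\otimes K$ be a vector space of forms vanishing on $\Pi_m$. Assume that
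\begin{itemize}
\item[$(a)$] $W$ generates $1$-jets at every point of $U(\bK)\setminus\Pi_m$;
\item[$(b)$] for each $Q \in \Pi_m$ some element of $W$ has a nonzero $1$-jet at $Q$.
\end{itemize}
Then there is a definite form $F \in F_0 + W$ such that $Y_F$ is smooth.
If in addition all forms in $W$ vanish on $\Sigma$, one can also achieve $Y_F(K) = \Pi_m$.
\end{proposition}
\begin{proof}
Choose a basis $G_1,\dots,G_l$ of $W$, and for $x \in \Aff^l$ put $F_x = F_0 + \sum x_kG_k$.
Fix a model ring $A$ containing $t$, the coefficients of $F_0,G_1,\dots,G_l$, and all the $F_0(\sigma)^{-1}$.

Step 1. Consider the pairs $(Q,x) \in (U\setminus\Pi_m)\times\Aff^l$, over $\bK$, such that the $1$-jet of $F_x$ at $Q$ is zero.
By $(a)$ they form a closed subset of codimension $\dim U + 1$, which therefore does not dominate $\Aff^l$.
By $(b)$, the vanishing of the $1$-jet of $F_x$ at a point of $\Pi_m$ is a proper closed condition on $x$.
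By $(a)$ again, so is the vanishing of $F_x$ at a point of $\Xi(A)\setminus\Pi_m$, and there are finitely many such points
by Corollary~\ref{xi}. We obtain a dense open subset $O \subset \Aff^l_{\bK}$ such that for $x \in O$ the zero scheme of $F_x$
in $U$ is smooth and misses $\Xi(A)\setminus\Pi_m$.

Step 2. For $M$ large, $F_x$ is definite whenever all the $x_k$ lie in $t^M\FF_p[t]$. This is an infinite subset of $K$,
so its $l$-th power is Zariski dense in $\Aff^l_\bK$ and meets $O$. Take $x$ in the intersection and put $F = F_x$.
Being definite, $F$ has no zeros on $\Sigma$. Hence $Y_F$ lies in $U$ and is smooth.

Step 3. Suppose that $W$ vanishes on $\Sigma$. The coefficients of $F$ lie in $A$, and $F(\sigma) = F_0(\sigma)$ is a unit
of $A$ for each $\sigma\in\Sigma$. Since $X_F(K)$ is empty, Proposition~\ref{finite} gives $Y_F(K) \subset \Xi(A)$.
By Step~1 we conclude that $Y_F(K) \subset \Pi_m$. The opposite inclusion holds by construction.
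\end{proof}

\subsection{Proof of the main theorem}

Put $N = n+2$. We choose $e$ and $W$ separately for the two parts of Theorem~\ref{main}.

For part $(i)$ take $m = 1$ and $D = e = \lfloor N/p\rfloor - 1$. Since $N \ge 3p$, we have $e \ge 2$ and
$$
p(D+1) \le N < p(e+2) \le pe^2.
$$
Let $F_0$ be given by Lemma~\ref{f0}, and let $W$ consist of all forms in $R_{pD}\otimes K$ vanishing at $Q_0$.
Condition $(b)$ of Proposition~\ref{perturb} follows from Corollary~\ref{jets}. To check $(a)$, take $Q \ne Q_0$ in $U(\bK)$,
and a linear form $\ell(u)$ over $\bK$ vanishing at $\rho(Q)$ but not at $\rho(Q_0)$. The section $\ell^D$ has zero $1$-jet at $Q$
and is nonzero at $Q_0$. By Corollary~\ref{jets} any $1$-jet at $Q$ comes from $R_{pD}\otimes\bK$.
Subtracting a multiple of $\ell^D$, we see that it comes from $W\otimes\bK$.

So Proposition~\ref{perturb} gives a definite form $F$ such that $Y = Y_F$ is smooth and contains $Q_0$.
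Since $X_F(K)$ is empty, $Y(K)$ is finite by Proposition~\ref{finite}.

For part $(ii)$ take $e = \lceil\sqrt{N/p}\,\rceil$ and $D = me$. Then $N \le pe^2$, and for $N$ sufficiently large we also have
$$
D \ge m+5,\qquad p(D+1) \le N.
$$
Let $F_0$ be given by Lemma~\ref{f0}. Let $I \subset K[u]$ be the space of forms of degree $D-2$ in $u$ which vanish on $\Sigma$
and on $\rho(\Pi_m)$, and let $W$ be the span of $I\cdot R_{2p}$. All forms in $W$ vanish on $\Sigma$ and on $\Pi_m$.

Let $Q \in U(\bK)\setminus\Pi_m$. Some cubic $u_iu_j(u_j-u_i)$ is nonzero at $Q$. Multiply it by $D-5 \ge m$ linear forms in $u$,
all nonzero at $Q$, such that each point of $\Pi_m$ is a zero of one of them. This gives an element of $I\otimes\bK$
which is nonzero at $Q$. Together with Corollary~\ref{jets} for $R_{2p}$, this proves $(a)$. For $(b)$ consider the form
$$
G = u_0u_1^{D-m-2}(u_1-u_0)\prod_{r=0}^{m-1}(u_0 + t^{pr+1}u_1) \in I\cdot u_1^2 \subset W.
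$$
In the coordinates used in~\eqref{qr} we have
$$
G/u_1^D = s(1-s)\prod_{r=0}^{m-1}(1 + t^{pr+1} - s).
$$
This polynomial in the coordinate $s$ has a simple zero at each point of $\Pi_m$, which proves $(b)$.
So Proposition~\ref{perturb} gives a definite form $F$ such that $Y = Y_F$ is smooth and $Y(K) = \Pi_m$.

In both cases $N \ge p(D+1)$, so by Proposition~\ref{fano} the variety $Y$ is Fano, of dimension $n$ and geometric Picard
number one. Since $F$ is definite, $X_F(K_v)$ is empty, and by Proposition~\ref{nocurves} every morphism from $\PP^1$ to $Y$
over $K_v$ is constant. A dominant rational map from a projective space to $Y$ over $K$ or $K_v$ would be nonconstant on
a general line, so there is no such map. This proves Theorem~\ref{main}. \qed

\end{document}
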